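\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\rank}{rank}

\allowdisplaybreaks[2]

\begin{document}

\title{Theta functions with insertions and lattices with long shadows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $L$ be a positive definite unimodular lattice of rank $n$ with no vectors of norm $1$, whose shortest characteristic vectors have norm $n-8k$. We prove that $n\leq 32k^2+70k$. This answers a question of Elkies from 1995; bounds were previously known for $k\leq 3$. A quadratic bound is also obtained for lattices of arbitrary determinant. It follows that, up to summands $\langle \pm 1\rangle$, only finitely many definite forms occur as intersection forms of smooth four-manifolds bounded by a given rational homology three-sphere.
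\end{abstract}

\noindent
{\it Keywords:} unimodular lattices; characteristic vectors; theta functions; intersection forms

\section{Introduction\label{intro}}

When the Seiberg--Witten equations opened a second route to Donaldson's diagonalization theorem \cite{Donaldson}, they also raised a problem in the geometry of numbers. Gauge theory shows that a definite intersection form cannot have short characteristic vectors, and one has to decide which forms have this property. Elkies \cite{Elkies1} settled the case needed for closed manifolds by means of theta series. For manifolds with boundary, the inequalities of Fr{\o}yshov \cite{Froyshov1} and Ozsv\'ath--Szab\'o \cite{OS} allow an error term depending on the boundary. Whether a bounded error leaves only finitely many forms is a question of Elkies \cite{Elkies2}, which we answer in this paper.

By a \textit{lattice} we mean a positive definite integral lattice $L$, and we call $x^2:=x\cdot x$ the \textit{norm} of $x$. A vector $\xi$ of the dual lattice $L^*$ is \textit{characteristic} if $\xi\cdot x\equiv x^2 \pmod 2$ for all $x\in L$. These vectors form a coset of $2L^*$, and their halves form the \textit{shadow} of $L$. If $L$ has rank $n$, its \textit{defect} is
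\begin{equation}
k(L):=\frac18\left(n-\min\{\xi^2 \mid \xi \text{ characteristic}\}\right). \label{defect}
\end{equation}
The defect is additive under orthogonal sums and vanishes for $\Z$. It is an integer when $L$ is unimodular, since then $\xi^2\equiv n \pmod 8$. Call a lattice \textit{reduced} if it has no vector of norm $1$. Every lattice splits as $\Z^a\oplus L_0$ with $L_0$ reduced, and $L_0$ has the same defect.

Elkies proved that a unimodular lattice has $k(L)\geq 0$, with equality only for $\Z^n$ \cite{Elkies1}. He also showed that there are fourteen reduced unimodular lattices of defect $1$, the largest being the shorter Leech lattice of rank $23$ \cite{Elkies2}. He then asked whether, for every $k$, the rank of a reduced unimodular lattice of defect $k$ is bounded. Gaulter \cite{Gaulter1} obtained the bounds $2907$ for $k=2$ and $8388630$ for $k=3$, and later lowered the first of these considerably \cite{Gaulter2}. For $k=2$ and minimal norm at least $3$, Nebe and Venkov \cite{NV} found the sharp bound $46$. To our knowledge no bound was known for any $k\geq 4$. Our main result covers every $k$.

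\begin{theorem}\label{ThmMain}
Let $L$ be a reduced unimodular lattice of rank $n$ and defect $k$. Then
\begin{equation}
n\leq 32k^2+70k. \label{MainBound}
\end{equation}
In particular, up to isometry there are only finitely many reduced unimodular lattices of each defect.
\end{theorem}

For $k=0$ this is Elkies' characterization of $\Z^n$. For $k=1,2$ it is weaker than \cite{Elkies2, Gaulter2}, while for $k=3$ it replaces $8388630$ by $498$. The sum of $k$ shorter Leech lattices shows that the right side of (\ref{MainBound}) cannot be lowered below $23k$. We do not know whether a linear bound holds.

The proof starts from the principle behind Krauel's work \cite{Krauel} on one-point theta functions for vertex operator algebras, which extends that of Miyamoto \cite{Miyamoto}. There a trace function carries two twists and an insertion. The modular group mixes the twists, and the failure of modularity consists entirely of terms with smaller insertions \cite[Theorem 1.1 and Proposition 3.6]{Krauel}. So the first insertion that gives a nonzero function transforms with no correction. We apply this to all pairs of twists of order two of a unimodular lattice, and count zeros at the cusps. The outcome, Proposition \ref{PropCusps}, constrains the shortest vectors in every class of $L/2L$.

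Since our lattices may be odd, we derive the required transformation law directly from Poisson summation. In this form it is classical, as is the observation that the first nonzero Taylor coefficient of a Jacobi form is modular \cite[\S 3]{EZ}. Theta series with harmonic coefficients were applied to long shadows in \cite{NV}, and signed sums over the shortest vectors of a class modulo $2$ occur in Fr{\o}yshov's work on instanton homology \cite{Froyshov2}. To pass from Proposition \ref{PropCusps} to a bound on the rank, we regard the set of shortest characteristic vectors as a Boolean function on $L/2L$. We then adapt the standard estimate of total influence by degree, as used by Nisan and Szegedy \cite{NS}.

Unimodularity can be dropped at the cost of larger constants. As in the work of Owens and Strle \cite{OwensStrle}, who extended \cite{Elkies1} to arbitrary determinants, this is done by gluing copies of the lattice.

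\begin{corollary}\label{CorIntegral}
Let $L$ be a reduced lattice of rank $n$, of any determinant, and set $\delta:=k(L)$. Then $\delta\geq 0$ and
\[
n\leq 1792\,\delta^2+506\,\delta .
\]
\end{corollary}

This has the following consequence in topology.

\begin{corollary}\label{CorTop}
Let $Y$ be an oriented rational homology three-sphere. There is a finite set $\mathcal{L}(Y)$ of lattices with the following property. If $W$ is a smooth compact oriented negative definite four-manifold with boundary $Y$, then the negative of its intersection form is isometric to $\Z^a\oplus L_0$ for some $a\geq 0$ and some $L_0\in\mathcal{L}(Y)$.
\end{corollary}

Choe and Park \cite{ChoePark} proved this finiteness for those $Y$ that also bound a smooth positive definite four-manifold, and for spherical $Y$. Corollary \ref{CorTop} needs no such hypothesis.

Section \ref{SectionBasics} fixes notation. Theorem \ref{ThmMain} and Corollary \ref{CorIntegral} are proved in Section \ref{SectionProofs}. In Section \ref{SectionExamples} we prove Corollary \ref{CorTop}, with explicit bounds in terms of the correction terms of $Y$.


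\section{Preliminaries and notation\label{SectionBasics}}

Until the proof of Corollary \ref{CorIntegral}, $L$ is a unimodular lattice of rank $n$ and defect $k$. We fix a characteristic vector $w\in L$ of the least possible norm $n-8k$.

\subsection{Theta functions}

Fix $v\in L\otimes\R$. For $e,f\in L$, $\tau$ in the upper half-plane and $t\in\mathbb{C}$, set
\[
\Theta_{e,f}(\tau,t):=\sum_{x\in L+e/2}\exp\left(\pi i\tau x^2+\pi i\,x\cdot f+2\pi i t\,x\cdot v\right).
\]
Changing $e$ or $f$ by an element of $2L$ changes this function at most by a sign. We have
\begin{align}
\Theta_{e,f}(\tau+1,t)&=\zeta\,\Theta_{e,\,e+f+w}(\tau,t), \label{ThetaT}\\
\Theta_{e,f}\left(-\frac1\tau,\frac t\tau\right)&=\zeta'\left(\frac{\tau}{i}\right)^{n/2}\exp\left(\frac{\pi i v^2t^2}{\tau}\right)\Theta_{f,e}(\tau,t), \label{ThetaS}
\end{align}
where $\zeta$ and $\zeta'$ are eighth roots of unity independent of $\tau$ and $t$. Indeed, for $x=\ell+e/2$ with $\ell\in L$ we have $x^2\equiv \ell\cdot(w+e)+e^2/4 \pmod 2$, which gives (\ref{ThetaT}). Equation (\ref{ThetaS}), with $\zeta'=\exp(-\pi i\,e\cdot f/2)$, is Poisson summation for $L=L^*$.

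We also use the valence formula: a nonzero holomorphic modular form of weight $\kappa$ for $\mathrm{SL}_2(\Z)$ vanishes at infinity to order at most $\kappa/12$ in $q=\exp(2\pi i\tau)$.

\subsection{Shortest vectors modulo two}

For $e\in L$ define
\[
N(e):=\min\{y^2\mid y\in e+2L\},\qquad M(e):=\{y\in e+2L\mid y^2=N(e)\}.
\]
Both depend only on the class of $e$ in $L/2L$, and $N(w)=n-8k$. A nonzero vector $b\in L$ is \textit{relevant} if $M(b)=\{b,-b\}$. By Voronoi's criterion these are the vectors that define facets of the Voronoi cell (see \cite{CS}), but only the definition is needed here. The elementary facts we require are the following.

\begin{lemma}\label{LemMin}
Let $e\in L$.
\begin{enumerate}
\item If $y\in M(e)$, then $\lvert y\cdot x\rvert\leq x^2$ for all $x\in L$.
\item If $y,y'\in M(e)$, then $u:=(y-y')/2$ and $u':=(y+y')/2$ are orthogonal vectors of $L$, with $u\in M(u)$ and $u'\in M(u')$. In particular, $N(u)+N(u')=N(e)$.
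\item If $u,u'\in L$ and $N(u)+N(u')=N(u+u')$, then $M(u)$ is orthogonal to $M(u')$, and addition maps $M(u)\times M(u')$ injectively into $M(u+u')$.
\item Every $y\in M(e)$ is a sum of mutually orthogonal relevant vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is the inequality $(y\pm 2x)^2\geq y^2$.

In part 2 we have $u,u'\in L$ and $4u\cdot u'=y^2-y'^2=0$. If $x\in u+2L$, then both $u'+x$ and $u'-x$ lie in $e+2L$. Averaging their norms gives $u'^2+x^2\geq N(e)=u'^2+u^2$. Thus $u\in M(u)$, and replacing $y'$ by $-y'$ gives $u'\in M(u')$.

In part 3, let $x\in M(u)$ and $x'\in M(u')$. The vectors $x\pm x'$ lie in $u+u'+2L$, and their norms have average $N(u+u')$. Hence both are shortest, and $x\cdot x'=0$. Addition is injective because the spans of $M(u)$ and $M(u')$ are orthogonal.

For part 4 we use induction on $y^2$. There is nothing to prove if $y=0$ or $y$ is relevant. Otherwise choose $y'\in M(e)\setminus\{\pm y\}$ and write $y=u+u'$ as in part 2. Both summands are nonzero, so by induction each is a sum of mutually orthogonal relevant vectors. If $b$ is one of the summands of $u$, then $u-2b\in M(u)$, so $b$ lies in the span of $M(u)$. The same holds for $u'$. By part 3, the summands of $u$ are orthogonal to those of $u'$.
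\end{proof}


\section{Proofs of theorems\label{SectionProofs}}

Subsections \ref{Step1}--\ref{Step3} contain everything we need from modular forms. In Subsection \ref{Step4} we split $w$ into orthogonal relevant vectors, and estimate in two ways how often a shortest characteristic vector attains equality against them in part 1 of Lemma \ref{LemMin}. The two estimates are compared in Subsection \ref{Step5}, which is the only place where $L$ is assumed to be reduced.

\subsection{Step one\label{Step1}}

We begin with the transformation law in the presence of an insertion. For $d\geq 0$ set
\[
\theta^{(d)}_{e,f}(\tau):=\frac1{d!}\sum_{x\in L+e/2}(x\cdot v)^d\exp\left(\pi i\,x\cdot f\right)q^{x^2/2},
\]
so that $\Theta_{e,f}(\tau,t)=\sum_{d\geq 0}(2\pi it)^d\,\theta^{(d)}_{e,f}(\tau)$.

\begin{lemma}\label{LemTrans}
With $\zeta$ and $\zeta'$ as in (\ref{ThetaT}) and (\ref{ThetaS}), we have
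\begin{align}
\theta^{(d)}_{e,f}(\tau+1)&=\zeta\,\theta^{(d)}_{e,\,e+f+w}(\tau), \label{InsT}\\
\theta^{(d)}_{e,f}\left(-\frac1\tau\right)&=\zeta'\left(\frac\tau i\right)^{n/2}\tau^d\sum_{0\leq s\leq d/2}\frac1{s!}\left(\frac{v^2}{4\pi i\tau}\right)^{s}\theta^{(d-2s)}_{f,e}(\tau). \label{InsS}
\end{align}
\end{lemma}

\begin{proof}
Compare the coefficients of $t^d$ in (\ref{ThetaT}) and (\ref{ThetaS}).
\end{proof}

\subsection{Step two\label{Step2}}

The terms with $s>0$ in (\ref{InsS}) disappear for the smallest insertion that gives a nonzero function. This allows us to apply the valence formula.

\begin{proposition}\label{PropCusps}
Let $e,f\in L$. Suppose there is a polynomial $p$ of degree at most $d$ on $L\otimes \R$ such that
\begin{equation}
\sum_{y\in M(e)}(-1)^{f\cdot(y-e)/2}\,p(y)\neq 0. \label{SignedSum}
\end{equation}
Then
\[
N(e)+N(f)+N(e+f+w)\leq n+2d.
\]
\end{proposition}

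\begin{proof}
Powers of linear forms span the polynomials, so we may assume $p(y)=(y\cdot v)^{d_1}$ with $v\in L\otimes\R$ and $0\leq d_1\leq d$. For this $v$, the coefficient of $q^{N(e)/8}$ in $\theta^{(d_1)}_{e,f}$ is a nonzero multiple of the sum (\ref{SignedSum}). Hence $\theta^{(d_1)}_{e,f}\neq 0$.

Put $(e_1,e_2,e_3):=(e,f,e+f+w)$. Whenever $\{\alpha,\beta,\gamma\}=\{1,2,3\}$ we have
\[
e_\alpha+e_\beta+w\equiv e_\gamma \pmod{2L}.
\]
Let $d_0\leq d_1$ be the least integer for which one of the six functions
\[
\vartheta_{\alpha\beta}:=\theta^{(d_0)}_{e_\alpha,e_\beta},\qquad \alpha\neq\beta,
\]
is not identically zero. By Lemma \ref{LemTrans} and the minimality of $d_0$, the identities
\[
\vartheta_{\alpha\beta}(\tau+1)=\vartheta_{\alpha\gamma}(\tau),\qquad
\vartheta_{\alpha\beta}\left(-\frac1\tau\right)=\left(\frac\tau i\right)^{n/2}\tau^{d_0}\,\vartheta_{\beta\alpha}(\tau)
\]
hold up to eighth roots of unity. The substitutions $(\alpha,\beta)\mapsto(\alpha,\gamma)$ and $(\alpha,\beta)\mapsto(\beta,\alpha)$ generate a transitive group of permutations of the six pairs. So none of the six functions is zero, and
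\[
\Pi:=\prod_{\alpha\neq\beta}\vartheta_{\alpha\beta}^{\,8}
\]
is a nonzero holomorphic modular form for $\mathrm{SL}_2(\Z)$ of weight $24n+48d_0$.

Since $\vartheta_{\alpha\beta}=O(q^{N(e_\alpha)/8})$, the order of $\Pi$ at infinity is at least $2\sum_\alpha N(e_\alpha)$. The valence formula gives $2\sum_\alpha N(e_\alpha)\leq 2n+4d_0$, and the claim follows.
\end{proof}

The case $e=f=0$, $p=1$ is Elkies' inequality $k\geq 0$.

\subsection{Step three\label{Step3}}

Other choices of the two twists and the insertion give the following.

\begin{lemma}\label{LemFour}
\begin{enumerate}
\item We have $N(e)\leq n$ for all $e\in L$.
\item Every relevant vector $b$ satisfies $b^2\leq 4k+1$.
\item We have $\lvert M(e)\rvert\geq 2^{N(e)-4k}$ for all $e\in L$.
\item If $c\in L$ and $\sum_{y\in M(w)}(-1)^{c\cdot(y-w)/2}\neq 0$, then $N(c)\leq 4k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, take $f=0$ and $p=1$ in Proposition \ref{PropCusps}. For part 4, take $(e,f)=(w,c)$ and $p=1$. This gives $n-8k+2N(c)\leq n$.

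For the other two parts we take $f=w$. The conclusion of Proposition \ref{PropCusps} then reads $2N(e)+n-8k\leq n+2d$. Therefore
\begin{equation}
\sum_{y\in M(e)}(-1)^{w\cdot(y-e)/2}\,p(y)=0\qquad\text{whenever }\deg p<N(e)-4k. \label{Moments}
\end{equation}
If $e=b$ is relevant, the polynomial $p(y)=b\cdot y+b^2$ vanishes at exactly one of the two points of $M(b)$. Thus (\ref{Moments}) forces $b^2-4k\leq 1$, which is part 2.

For part 3 we may assume that $d:=N(e)-4k$ is positive. Choose a basis $x_1,\dots,x_n$ of $L$, and for $y\in M(e)$ write $(y-e)/2=\sum_j \ell_j(y)x_j$. Choose an integer $h$ with $\ell_j(y)+h\geq 0$ for all $j$ and $y$, and set
\[
F(t_1,\dots,t_n):=\sum_{y\in M(e)}(-1)^{w\cdot(y-e)/2}\prod_{j=1}^n t_j^{\,\ell_j(y)+h}.
\]
Expand $F$ in powers of the $t_j-1$. The coefficient of $\prod_j(t_j-1)^{a_j}$ is the integer
\[
\sum_{y\in M(e)}(-1)^{w\cdot(y-e)/2}\prod_{j=1}^n\binom{\ell_j(y)+h}{a_j},
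\]
and by (\ref{Moments}) it vanishes when $\sum_j a_j<d$. Hence the value of $F$ at every point of $\{\pm1\}^n$ is divisible by $2^d$. At the point $t_j=(-1)^{w\cdot x_j}$ this value is $\pm\lvert M(e)\rvert$. Since $M(e)$ is not empty, $\lvert M(e)\rvert\geq 2^d$.
\end{proof}

\subsection{Step four\label{Step4}}

Let $X:=M(w)$ be the set of shortest characteristic vectors. By part 4 of Lemma \ref{LemMin} we may write
\begin{equation}
w=b_1+\cdots+b_r,\qquad \sum_{j=1}^r b_j^2=n-8k, \label{Split}
\end{equation}
with $b_1,\dots,b_r$ mutually orthogonal and relevant ($r=0$ if $w=0$). All of the vectors $\pm b_1\pm\cdots\pm b_r$ belong to $X$. For $y\in X$ define
\[
I(y):=\left\{j\in\{1,\dots,r\} \;\middle|\; \lvert y\cdot b_j\rvert=b_j^2\right\}.
\]
We write $\Prob$ and $\E$ for probability and expectation when $y$ is chosen uniformly from $X$. The first lemma says that $I(y)$ omits few indices on average.

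\begin{lemma}\label{LemLower}
We have $\E\,\lvert I(y)\rvert\geq r-8k$.
\end{lemma}

\begin{proof}
For $c\in L/2L$ set $A(c):=\sum_{y\in X}(-1)^{c\cdot(y-w)/2}$. Since $L$ is unimodular, the inner product is nondegenerate on $L/2L$. Orthogonality of characters gives, for every $b\in L$,
\begin{equation}
2^{-n}\sum_{c\in L/2L}A(c)^2(-1)^{c\cdot b}=\left\lvert\left\{(y,y')\in X\times X \;\middle|\; \frac{y-y'}{2}\in b+2L\right\}\right\rvert. \label{Parseval}
\end{equation}
By part 2 of Lemma \ref{LemMin}, each pair counted on the right has $(y-y')/2\in M(b)$. For $b=0$ this means $y=y'$, so the right side equals $\lvert X\rvert$. For $b=b_j$ it means $y'=y\mp 2b_j$, because $b_j$ is relevant. The vector $y\mp2b_j$ lies in $X$ exactly when $y\cdot b_j=\pm b_j^2$. So for $b=b_j$ the right side of (\ref{Parseval}) is the number of $y\in X$ with $j\in I(y)$. Summing over $j$, we obtain
\begin{equation}
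\E\,\lvert I(y)\rvert=\frac{\sum_c A(c)^2\sum_{j=1}^r(-1)^{c\cdot b_j}}{\sum_c A(c)^2}. \label{Average}
\end{equation}

Consider a class with $A(c)\neq0$. By part 4 of Lemma \ref{LemFour} it has a representative $c\in L$ with $c^2\leq 4k$. Choose signs $\varepsilon_j$ with $\varepsilon_j\,c\cdot b_j\geq0$. Part 1 of Lemma \ref{LemMin}, applied to $\sum_j\varepsilon_jb_j\in X$, gives
\[
\sum_{j=1}^r\lvert c\cdot b_j\rvert\leq c^2\leq 4k.
\]
Hence at most $4k$ of the integers $c\cdot b_j$ are odd, and $\sum_j(-1)^{c\cdot b_j}\geq r-8k$. The lemma now follows from (\ref{Average}).
\end{proof}

The second lemma says that $I(y)$ seldom contains many indices with $b_j^2>1$.

\begin{lemma}\label{LemUpper}
For every $T\subseteq\{1,\dots,r\}$ we have
\[
\Prob\left(T\subseteq I(y)\right)\leq 2^{4k}\prod_{j\in T}2^{\,1-b_j^2}.
\]
\end{lemma}

\begin{proof}
Fix signs $\varepsilon_j$ for $j\in T$, and set
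\[
u:=\sum_{j\in T}\varepsilon_jb_j,\qquad u':=\sum_{j\notin T}b_j .
\]
Both $u'+u$ and $u'-u$ lie in $X$. By part 2 of Lemma \ref{LemMin} we have $N(u)=u^2$ and $N(u)+N(u')=N(w)$. Part 3 of that lemma and part 3 of Lemma \ref{LemFour} then give
\begin{equation}
\lvert M(u')\rvert\leq\frac{\lvert X\rvert}{\lvert M(u)\rvert}\leq 2^{4k-u^2}\lvert X\rvert. \label{Face}
\end{equation}

Suppose $y\in X$ satisfies $y\cdot b_j=\varepsilon_jb_j^2$ for all $j\in T$. Then $y\cdot u=u^2$, so $(y-u)^2=N(w)-u^2=N(u')$. Also $y-u\in u'+2L$, and therefore $y-u\in M(u')$. By (\ref{Face}), the proportion of such $y$ in $X$ is at most $2^{4k-u^2}$. Since $u^2=\sum_{j\in T}b_j^2$, summing over the $2^{\lvert T\rvert}$ choices of signs proves the lemma.
\end{proof}

\subsection{Step five\label{Step5}}

\noindent\textit{Proof of Theorem \ref{ThmMain}.}\,\,\,
Since $L$ is reduced, part 2 of Lemma \ref{LemFour} shows that the vectors in (\ref{Split}) satisfy
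\begin{equation}
2\leq b_j^2\leq 4k+1. \label{Norms}
\end{equation}

We first bound $r$. The set $I(y)$ has $2^{\lvert I(y)\rvert}$ subsets, so Lemma \ref{LemUpper} and (\ref{Norms}) give
\[
\E\,2^{\lvert I(y)\rvert}=\sum_T\Prob\left(T\subseteq I(y)\right)\leq 2^{4k}\prod_{j=1}^r\left(1+2^{\,1-b_j^2}\right)\leq 2^{4k}\left(\frac32\right)^r.
\]
By Jensen's inequality and Lemma \ref{LemLower}, the left side is at least $2^{r-8k}$. Thus $(4/3)^r\leq 2^{12k}$. As $(4/3)^{29}>2^{12}$, we conclude that
\begin{equation}
r\leq 29k. \label{rBound}
\end{equation}

Next set $\sigma(y):=\sum_{j\in I(y)}(b_j^2-1)$. Using Lemma \ref{LemUpper} again,
\[
\E\,2^{\sigma(y)}=\sum_T\Prob\left(I(y)=T\right)\prod_{j\in T}2^{\,b_j^2-1}\leq 2^{4k+r},
\]
so $\E\,\sigma(y)\leq 4k+r$ by Jensen's inequality. On the other hand, (\ref{Split}) and (\ref{Norms}) show that for every $y\in X$,
\[
n-8k-r=\sum_{j=1}^r\left(b_j^2-1\right)\leq\sigma(y)+4k\left(r-\lvert I(y)\rvert\right).
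\]
Taking expectations and applying Lemma \ref{LemLower}, we find
\[
n-8k-r\leq 4k+r+32k^2 .
\]
Together with (\ref{rBound}), this gives $n\leq 32k^2+12k+2r\leq 32k^2+70k$. The last assertion of the theorem follows because there are only finitely many lattices of given rank and determinant. \hfill\qed\\

\noindent\textit{Proof of Corollary \ref{CorIntegral}.}\,\,\,
Now let $L$ be a reduced lattice of rank $n$, defect $\delta$ and determinant $D$. Write $D-1$ as a sum of four squares. Multiplication by the corresponding quaternion is a $4\times4$ integer matrix $Q$ with $Q^{\mathsf T}Q=(D-1)\,\mathrm{Id}$. Set
\[
U:=L^8+\left\{(x,Qx)\mid x\in(L^*)^4\right\}\subseteq (L^*)^8 .
\]
We have $(x,Qx)\cdot(x',Qx')=D\,x\cdot x'\in\Z$, so $U$ is integral. It contains $L^8$ with index $D^4$, and is therefore unimodular.

A characteristic vector $\omega$ of $U$ is also characteristic for $L^8$. Hence $0\leq k(U)\leq k(L^8)=8\delta$. Write $U=\Z^a\oplus U_0$ with $U_0$ reduced of rank $n_0$. Then $8n=a+n_0$, and Theorem \ref{ThmMain} gives
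\begin{equation}
n_0\leq 2048\,\delta^2+560\,\delta. \label{n0Bound}
\end{equation}
To bound $a$, we look for a short vector among the characteristic vectors $\omega+2h$ of $L^8$, where $h\in(L^*)^8$.

Let $x_1,\dots,x_a$ be the standard basis of $\Z^a$, and put $h_j:=h\cdot x_j$. Since $L$ is reduced, no $x_j$ lies in $L^8$. So $h\mapsto\exp(2\pi ih_j)$ is a nontrivial character of the finite group $(L^*)^8/U$, and $\cos^2(\pi h_j)$ has average $1/2$ on this group. We may therefore choose $h$ with
\[
\sum_{j=1}^a\cos^2(\pi h_j)\leq \frac a2 .
\]
Let $\lVert h_j\rVert$ be the distance from $h_j$ to $\Z$. Each $\omega\cdot x_j$ is odd. Hence, after changing $h$ by an element of $\Z^a$, we have
\[
\left\lvert(\omega+2h)\cdot x_j\right\rvert=1-2\lVert h_j\rVert\leq\lvert\cos(\pi h_j)\rvert\qquad (1\leq j\leq a),
\]
where the inequality is the concavity of the cosine on $[0,\pi/2]$.

It remains to reduce the component in $U_0\otimes\R$, for which we use a standard halving argument (compare \cite{GMR}). Let $\rho$ be the covering radius of $2U_0$. Every point of $U_0\otimes\R$ is within $\rho/2$ of $U_0$. By part 1 of Lemma \ref{LemFour}, every point of $U_0$ is within $\sqrt{n_0}$ of $2U_0$. Thus $\rho\leq\rho/2+\sqrt{n_0}$, that is, $\rho^2\leq4n_0$. After changing $h$ by an element of $U_0$, we obtain
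\[
a+n_0-64\delta=8n-8k(L^8)\leq(\omega+2h)^2\leq\frac a2+4n_0 .
\]
So $a\leq 6n_0+128\delta$, and $n\leq\frac78n_0+16\delta$. The corollary follows from (\ref{n0Bound}). \hfill\qed


\section{Application: definite four-manifolds with boundary\label{SectionExamples}}

Let $Y$ be an oriented rational homology three-sphere. To each of its finitely many $\mathrm{Spin}^c$ structures $\mathfrak t$, Ozsv\'ath and Szab\'o attach a rational number $d(Y,\mathfrak t)$, the correction term. They prove \cite[Theorem 9.6]{OS} that if $W$ is a smooth compact oriented negative definite four-manifold with boundary $Y$, then every $\mathrm{Spin}^c$ structure $\mathfrak s$ on $W$ satisfies
\begin{equation}
c_1(\mathfrak s)^2+b_2(W)\leq 4\,d\left(Y,\mathfrak s|_Y\right). \label{OSIneq}
\end{equation}
Let $d_Y$ be the largest of the numbers $d(Y,\mathfrak t)$.\\

\noindent\textit{Proof of Corollary \ref{CorTop}.}\,\,\,
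Let $L$ be $H_2(W;\Z)$ modulo torsion, equipped with the negative of the intersection form. Write $L=\Z^a\oplus L_0$ with $L_0$ reduced.

The manifold $W$ has a $\mathrm{Spin}^c$ structure $\mathfrak s$. The image of $c_1(\mathfrak s)$ under the surjection $H^2(W;\Z)\to L^*$ is a characteristic vector $\xi$, and $c_1(\mathfrak s)^2=-\xi^2$. Twisting $\mathfrak s$ by a class in $H^2(W;\Z)$ adds twice that class to $c_1(\mathfrak s)$. Hence every characteristic vector of $L$ arises in this way, and (\ref{OSIneq}) gives
\[
k(L_0)=k(L)\leq \frac{d_Y}{2}.
\]
By Corollary \ref{CorIntegral},
\begin{equation}
\rank L_0\leq 448\,d_Y^2+253\,d_Y. \label{TopBound}
\end{equation}

The exact sequence $H_2(W;\Z)\to H_2(W,Y;\Z)\to H_1(Y;\Z)$ and Poincar\'e duality show that $L^*/L$ is a subquotient of $H_1(Y;\Z)$. So $\det L_0\leq\lvert H_1(Y;\Z)\rvert$. We may take $\mathcal L(Y)$ to be a set of representatives of the finitely many isometry classes of lattices satisfying this bound and (\ref{TopBound}). \hfill\qed\\

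If $Y$ is an integral homology sphere, then $L$ is unimodular and $Y$ has a single correction term $d(Y)$. In this case Theorem \ref{ThmMain} sharpens (\ref{TopBound}) to
\[
\rank L_0\leq 8\,d(Y)^2+35\,d(Y).
\]
For $Y=S^3$ the right side is zero, and we recover Donaldson's theorem. The corresponding statements for positive definite four-manifolds follow by reversing orientations.


\end{document}
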